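\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\R{\mathbb{R}}
\def\T{\mathcal{T}}
\def\e{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\title[The least $\alpha$-energy of a homotopy class]{\bf The least $\alpha$-energy of a homotopy class and branched networks of necks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the least $\alpha$-energy of a homotopy class of maps from a closed surface into any closed manifold, with an error $o(\sqrt{\alpha-1})$ which is uniform over all classes of bounded $\alpha$-energy. The formula gives the exact defect in the energy identity for minimizers. It also shows that, in a fixed class, the necks converge to an optimal network for Gilbert's branched transport problem with exponent $1/2$. The results hold for domains of every dimension $n\ge2$, where the exponent is $1-1/n$.
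\end{abstract}
\maketitle

\section{\bf Introduction}

Let $\Sigma$ be a closed connected oriented Riemannian manifold of dimension $n\ge2$, and let $N\subset\R^K$ be a closed connected Riemannian manifold. All maps into $N$ will be continuous and of class $W^{1,n}$. For $\alpha\geq1$ put
$$E(u)=\frac1n\int_\Sigma|\nabla u|^n,\qquad E_\alpha(u)=\frac1n\int_\Sigma\{(1+|\nabla u|^n)^\alpha-1\}.$$
For a free homotopy class $H$ we write
$$m(H)=\inf_{u\in H}E(u),\qquad m_\alpha(H)=\inf_{u\in H}E_\alpha(u).$$
These infima do not change if only Lipschitz maps are admitted. A \emph{minimizer} is a map which attains the infimum of its own class.

When $n=2$, $E$ is the Dirichlet energy and $E_\alpha$ is the approximation of Sacks and Uhlenbeck \cite{SU}, whose critical points are the $\alpha$-harmonic maps. A class need not contain a minimizer of $E$, but it contains a minimizer of $E_\alpha$ for every $\alpha>1$. As $\alpha\to1$, a sequence of bounded $\alpha$-energy splits into a weak limit, finitely many bubbles, and the necks between them. This leads to two problems. How much energy is not accounted for by the weak limit and the bubbles? And what becomes of the necks?

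Let us recall what is known. In a fixed homotopy class, Duzaar and Kuwert \cite{DK} decomposed $m(H)$ into energies of minimizers, in every dimension. For surfaces, Chen and Tian \cite{CT} proved that minimizers in a fixed class lose no energy and that their necks tend to geodesics. The energy identity also holds under an entropy condition, by Lamm \cite{La}, and for spheres and homogeneous targets, by Li and Zhu \cite{LZ} and Bayer and Roberts \cite{BR}. See \cite{nh} for recent work on $n$-harmonic maps. For general targets, Li and Wang \cite{LW1} expressed the limiting $\alpha$-energy through the blow-up radii, and found the length of the neck in terms of the radius when there is one bubble. In \cite{LW2} they showed that the energy identity can fail, even for minimizers, if the homotopy class varies. These results do not say which radii and which necks a given class produces, nor how much energy it loses.

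In this paper we answer these questions for minimizers, with no assumption on the target. We do not treat non-minimizing critical points.

By a \emph{tree} $\T$ we mean the following data:
\begin{itemize}
\item a finite combinatorial tree with root $0$, the parent of a vertex $i\ne0$ being denoted by $i^-$;
\item maps $v_0:\Sigma\to N$ and $v_i:S^n\to N$ for $i\neq0$, possibly constant;
\item for each $i\ne0$, marked points $p_i$, $q_i$ in the domains of $v_{i^-}$, $v_i$, and a path $\gamma_i$ of finite length $L_i$ from $v_{i^-}(p_i)$ to $v_i(q_i)$.
\end{itemize}
Take the oriented connected sum of the domains at the marked points, and map the connecting cylinders along the paths. (Coinciding marked points are first moved apart. Since $\pi_n$ is abelian, it does not matter how.) This defines a class $[\T]$ of maps $\Sigma\to N$, which is unchanged by continuous deformations of the data. We call $\T$ \emph{minimizing} if every $v_i$ is a minimizer of $E$.

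Put $\e=\alpha-1$, $\omega=|S^{n-1}|$ and
$$\kappa=\Big(\frac\omega n\Big)^{1/n}\Big(\frac{n\e}{n-1}\Big)^{1-1/n}.$$
For surfaces, $\kappa=\sqrt{2\pi(\alpha-1)}$. Starting from the leaves, define
\begin{equation}\label{W}
W^i=E(v_i)+\sum_{j^-=i}\big((W^j)^{1/n}+\kappa L_j\big)^n,\qquad W_\alpha(\T)=W^0 .
\end{equation}
Let $w_\alpha(H)$ be the infimum of $W_\alpha(\T)$ over all minimizing trees with $[\T]=H$. Our main result is the following.

\begin{thm}\label{main}
For every $\Lambda<\infty$,
$$m_\alpha(H)=w_\alpha(H)+o\big((\alpha-1)^{1-1/n}\big)\qquad\text{as }\alpha\searrow1,$$
uniformly over all classes $H$ for which $m_\alpha(H)\le\Lambda$ or $w_\alpha(H)\le\Lambda$.
\end{thm}

The paths in this theorem may be as long as $1/\kappa$. Even so, the error is smaller than the effect of changing one of their lengths by a fixed amount.

Now fix the class. Let $M_i$ be the sum of $E(v_j)$ over $i$ and all its descendants. Put
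$$E(\T)=\sum_iE(v_i),\qquad G(\T)=\sum_{i\ne0}M_i^{1-1/n}L_i,$$
$$\mathcal G(H)=\inf\{G(\T):[\T]=H,\ E(\T)=m(H)\}.$$
The functional $G$ is the branched transport cost of Gilbert \cite{Gi} and Xia \cite{Xi}. Energy is carried from the root to the bubbles, and transport along the images of the $v_i$ is free.

\begin{thm}\label{fixed}
For every class $H$ the infimum $\mathcal G(H)$ is attained, and
$$m_\alpha(H)=m(H)+n\kappa\,\mathcal G(H)+o(\kappa).$$
Let $u_k\in H$ minimize $E_{\alpha_k}$, where $\alpha_k\searrow1$. Along a subsequence, the weak limit, the bubbles and the limits of the necks form a tree which attains $\mathcal G(H)$, and $u_k(\Sigma)$ converges to the image of this tree in the Hausdorff distance. The blow-up radii $\lambda_i^k$, with $\lambda_0^k=1$, satisfy
\begin{equation}\label{rate}
(\alpha_k-1)^{1/n}\log\frac{\lambda^k_{i^-}}{\lambda^k_i}\longrightarrow L_i\Big(\frac{(n-1)\omega}{n^2M_i}\Big)^{1/n}.
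\end{equation}
\end{thm}

Thus the necks disappear for every such sequence if $\mathcal G(H)=0$, and for none if $\mathcal G(H)>0$. For $n=2$ and one bubble, \eqref{rate} is the length formula of \cite{LW1}. When the class varies we obtain the corrected energy identity.

\begin{thm}\label{vary}
{\rm (1)} Let $u_k$ be minimizers of $E_{\alpha_k}$ in arbitrary classes, with $\alpha_k\searrow1$ and bounded $\alpha_k$-energy. Pass to a subsequence with bubble trees $\T_k$, as constructed in Section 2, such that $\kappa_kL_i^k\to l_i$. Then $\lim E_{\alpha_k}(u_k)$ is given by \eqref{W} with $l_j$ in place of $\kappa L_j$. In particular, the energy identity
$$\lim_{k\to\infty} E_{\alpha_k}(u_k)=\sum_i E(v_i)$$
holds if and only if all $l_i$ vanish.

{\rm (2)} The energy identity holds for all such sequences if and only if $\{H:m(H)\le\Lambda\}$ is finite for every $\Lambda$. This condition does not depend on the metrics of $\Sigma$ and $N$.
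\end{thm}

The formula comes from a competition between two effects. Increasing the conformal length of a neck lowers its energy, but it shrinks everything inside the neck, and this raises the $\alpha$-energy. Our test maps refine the logarithmic necks of \cite{DK,LW1,LW2}, and the negative half of Theorem \ref{vary}(2) uses the intermediate value argument of \cite{LW2}. For the lower bound we cut only the very long necks, and compare each remaining piece with the infimum of its own homotopy class. In this way no rate of convergence of the bubbles is needed, and hence no nondegeneracy or analyticity.

\section{\bf Minimizing $\alpha$-harmonic maps}

Let $1\le\alpha\le2$ and $\Phi(s)=((1+s^n)^\alpha-1)/n$. This function is convex, and
\begin{equation}\label{Phi}
\begin{gathered}
\max\{s^n,s^{n\alpha}\}\le n\Phi(s)\le\alpha s^n(1+s^n)^\e,\\
\mu^n\Phi(s)\le\Phi(\mu s)\le\mu^{n\alpha}\Phi(s)\quad\text{for }\mu\ge1 .
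\end{gathered}
\end{equation}
So precomposition with a conformal diffeomorphism that stretches lengths by at most $\mu\ge1$ multiplies $E_\alpha$ by at most $\mu^{n\e}$. Replacing the metric on a ball $B_\rho$ by the Euclidean metric of normal coordinates changes $E_\alpha$ by a factor $1+O(\rho^2)$.

We write $\Pi$ for the nearest point projection onto $N$, and a bar for the mean over a sphere. The pointwise bound for $|f-\bar f|$ by a potential of $|\nabla f|$, Jensen's inequality and \eqref{Phi} give
\begin{equation}\label{Poin}
\int_{S^{n-1}}\Phi(\mu|f-\bar f|)\le C\int_{S^{n-1}}\Phi(\mu|\nabla f|)\qquad\text{for all }\mu>0 .
\end{equation}
If $u$ has small oscillation on $\partial B_\rho$, its \emph{cone extension} is
$$\hat u(z)=\Pi\Big(\bar u+\frac{|z|}\rho\big(u(\rho z/|z|)-\bar u\big)\Big).$$
By the Sobolev embedding on the sphere and by \eqref{Poin}, respectively,
\begin{equation}\label{cone}
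(\osc_{\partial B_\rho}u)^n\le C\rho\int_{\partial B_\rho}\Phi(|\nabla u|),\qquad
E_\alpha(\hat u,B_\rho)\le C\rho\int_{\partial B_\rho}\Phi(|\nabla u|).
\end{equation}

We use two known facts. There is $\delta_0>0$ such that every map $S^n\to N$ with $E<\delta_0$ is null-homotopic \cite{Wh}. Minimizers of $E$ in a homotopy class are $C^1$ \cite{HL,DK}.

\begin{lem}\label{small}
There are $\delta_1,\rho_1,\beta,C>0$, independent of $\alpha$, with the following property. If $u$ is a minimizer of $E_\alpha$, $\rho\le\rho_1$ and $E_\alpha(u,B_\rho(x))\le\delta_1$, then
$$|u(y)-u(y')|\le CE_\alpha(u,B_\rho(x))^{1/n}\big(d(y,y')/\rho\big)^\beta\qquad\text{on }B_{\rho/4}(x).$$
\end{lem}

\begin{proof}
Put $e(\sigma)=E_\alpha(u,B_\sigma(y))$ for $B_\sigma(y)\subset B_\rho(x)$. We claim that $e\le C\sigma e'$ almost everywhere. This is clear where $\sigma e'\ge\delta_1$. Elsewhere $\hat u$ is defined, and together with $u|_{B_\sigma(y)}$ it forms a sphere of energy at most $C\delta_1<\delta_0$. Hence $\hat u$ is a competitor, and \eqref{cone} proves the claim. Integrate it and apply Morrey's Dirichlet growth theorem.
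\end{proof}

For the rest of this section, $u_k$ is a minimizer of $E_{\alpha_k}$ with $E_{\alpha_k}(u_k)\le\Lambda$. Either $\alpha_k\searrow1$, or $\alpha_k=1$ for all $k$. We pass to subsequences freely, take $k$ large, and often omit the index $k$. Fix a small $\delta\in(0,\delta_1)$, depending only on $\Sigma$ and $N$. The next lemma is the usual selection of scales.

\begin{lem}\label{dec}
There are a finite rooted tree, a number $R>1$, points $x_i^k$ for $i\neq0$, and radii $\lambda_i^k$ with $\lambda_0^k=1$, such that the following hold.
\begin{enumerate}
\item $\lambda_i/\lambda_{i^-}\to0$. The point $x_i$ converges to a point $p_i$, in $\Sigma$ if $i^-=0$, and otherwise in the coordinates $z\mapsto\exp_{x_{i^-}}(\lambda_{i^-}z)$. Children of the same vertex have distinct limits.
\item Away from the points $p_j$ of the children, $u_k$ converges to a map $v_0$, and $u_k(\exp_{x_i}(\lambda_i\,\cdot))$ converges to a map $v_i$. The convergence is locally uniform and locally weak in $W^{1,n}$.
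\item For $x$ in the neck $Z_i=\{R\lambda_i\le d(\cdot,x_i)\le\lambda_{i^-}/R\}$, the ball of radius $d(x,x_i)/8$ about $x$ has $\alpha$-energy less than $\delta$.
\item If $i\ne0$ is a leaf, then $E_\alpha(u_k,B_{R\lambda_i}(x_i))\ge\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider balls of radius at most $\rho_1$ and $\alpha$-energy at least $\delta$. Choose among them, successively, a ball $B_{s_a}(y_a)$ of least radius which is disjoint from those already chosen. This stops after at most $\Lambda/\delta$ steps. Any ball $B_\rho(x)$ of the kind considered meets a chosen ball with $s_a\le\rho$. Hence, with
$$\rho_k(x)=\min\{\rho_1,\ \min_a(d(x,y_a)+s_a)\},$$
the ball of radius $\rho_k(x)/4$ about $x$ has $\alpha$-energy less than $\delta$.

We may assume that the number of balls is constant, and that all ratios among the numbers $1$, $s_a$ and $d(y_a,y_b)$, $a\ne b$, converge in $[0,\infty]$. Consider the sequences $(x,\lambda)$ of the form $(y_a,s_a)$ or $(y_a,d(y_a,y_b))$ with $\lambda\to0$. Suppose that $d(x,x')=O(\lambda)$. We identify $(x',\lambda')$ with $(x,\lambda)$ if $\lambda'\asymp\lambda$, and place it below $(x,\lambda)$ if $\lambda'=o(\lambda)$. Adding a root, we obtain a finite tree.

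If two children had the same limit, their distance would give an intermediate vertex. This proves (1). Away from the $p_j$ we have $\rho_k\ge c\lambda_i$ locally in the $i$-th chart, so (2) follows from Lemma \ref{small}. There is no vertex between $i$ and $i^-$, so each distance $d(y_a,x_i)$ is either $O(\lambda_i)$ or at least $c\lambda_{i^-}$. For large $R$ this gives $\rho_k(x)\ge d(x,x_i)/2$ on $Z_i$, and hence (3). Finally $s_a\le d(y_a,y_b)$, so every leaf is represented by some $(y_a,s_a)$. This proves (4).
\end{proof}

On $Z_i$ we use the coordinates $(t,\theta)\mapsto\exp_{x_i}(e^{-t}\theta)$, with $t\in[a_i,b_i]$ and $\theta\in S^{n-1}$. Let $Z(t,j)$ be the part over $[t-j,t+j]$, and put $d(t)=\min\{t-a_i,b_i-t\}$. By Lemma \ref{small}, $u_k$ is within $C\delta^{1/n}$ of the path $c(t)=\Pi(\bar u_k(t))$ on $Z_i$.

\begin{lem}\label{decay}
There are $\beta,C>0$, independent of $k$, such that for $d(t)\ge2$,
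$$E_\alpha(u_k,Z(t,1))+(\osc_{Z(t,1)}u_k)^n\le C(e^{-\beta d(t)}+\e).$$
\end{lem}

\begin{proof}
Put $D_j=E_\alpha(u_k,Z(t,j))$. Let $J$ be the largest integer with $J\le d(t)$ and $\e J^2\le1$, and let $1\le j<J$. For a large constant $Q$ we build a competitor in two steps.

First replace $u_k$ by $c(t)$ on $Z(t,j)$. On the two adjacent unit cylinders interpolate by $\Pi(\chi u_k+(1-\chi)\bar u_k)$, where $\chi$ is a cutoff function of $t$. By \eqref{Poin} and Jensen's inequality, the interpolations have $\alpha$-energy at most $C(D_{j+1}-D_j)$, and the middle part has $\alpha$-energy at most $CD_j$.

Next run through the middle part $Q$ times more slowly, and shrink the ball inside it by the factor $e^{-2(Q-1)j}$ to make room. By \eqref{Phi}, the energy of the middle part is multiplied by at most $CQ^{1-n}e^{2n\e Qj}$. That of the ball is multiplied by at most $e^{2n\e Qj}(1+Ce^{-2t})$.

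Neither step changes the homotopy class. Since $\e j\le\sqrt\e\to0$, minimality gives
$$D_j\le CQ^{1-n}D_j+C(D_{j+1}-D_j)+C(Q\e j+e^{-2t}).$$
Fix $Q$ so large that the first term on the right can be absorbed. Filling the hole, we obtain $D_j\le\vartheta D_{j+1}+C(\e j+e^{-2t})$ with a fixed $\vartheta<1$. Therefore
$$D_1\le\vartheta^{J-1}\Lambda+C(\e+e^{-2t}).$$
By the choice of $J$, and since $t\ge d(t)$, this is the energy bound. The oscillation bound follows from it and Lemma \ref{small}.
\end{proof}

Letting $k\to\infty$, we see that each $v_i$ extends continuously over its punctures, to $\Sigma$ or to $S^n=\R^n\cup\{\infty\}$.

\begin{lem}\label{leaf}
If $i\ne0$ is a leaf, then $v_i$ is not constant. For every vertex, $\lambda_i^{-n\e}\le C$.
\end{lem}

\begin{proof}
Suppose that $v_i$ is constant, and fix a large $d$. Then $u_k$ has oscillation $o(1)$ on the ball bounded by $\{t=b_i-d\}$. Compare it with the cone extension from a suitable sphere with $b_i-d\le t\le b_i-d+1$. By \eqref{cone} and Lemmas \ref{dec}(4) and \ref{decay}, we get $\delta\le C(e^{-\beta d}+\e)$, which is false for large $d$ and $k$.

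Since $v_i$ is not constant, \eqref{Phi}, scaling and H\"older's inequality give $\Lambda\ge c\lambda_i^{-n\e}$. Every other vertex has a larger radius than some leaf.
\end{proof}

We now define the \emph{bubble tree} $\T_k$ of $u_k$. Put $h=(\log\e)^2$. Call $Z_i$ \emph{short} if $b_i-a_i\le4h$, and \emph{long} otherwise. We may assume that this does not depend on $k$. If $\e=0$, all necks are called short.

Consider a short neck, or an end of length $h+1$ of a long neck. By Lemma \ref{decay}, the oscillation of $u_k$ on the part of it where $d(t)\ge d_0$ is at most
\begin{equation}\label{osc}
Ce^{-\beta d_0/n}+C\e^{1/n}h=Ce^{-\beta d_0/n}+o(1).
\end{equation}
The second term is absent if $\e=0$. So $v_{i^-}(p_i)=v_i(\infty)$ when $Z_i$ is short, and in this case we let $\gamma_i^k$ be the constant path.

In a long neck choose $a_i'\in[a_i+h,a_i+h+1]$ and $b_i'\in[b_i-h-1,b_i-h]$ such that both corresponding spheres satisfy
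\begin{equation}\label{cut}
\rho\int_{\partial B_\rho}\Phi(|\nabla u_k|)\le C\e .
\end{equation}
This is possible by Lemma \ref{decay}. Then choose $\theta_i\in S^{n-1}$ for which $u_k(\cdot,\theta_i)$ is absolutely continuous and
\begin{equation}\label{ray}
\int_{a_i'}^{b_i'}e^{n\e t}|\partial_tu_k(t,\theta_i)|^n\,dt\le\frac1\omega\int_{a_i'}^{b_i'}\!\!\int_{S^{n-1}}e^{n\e t}|\partial_tu_k|^n\,d\theta\,dt .
\end{equation}
By \eqref{osc}, the ends of the path $u_k(\cdot,\theta_i)|_{[a_i',b_i']}$ tend to $v_{i^-}(p_i)$ and $v_i(\infty)$. Let $\gamma_i^k$ be this path, joined to these two points by geodesics of length $o(1)$.

The maps $v_i$, the points $p_i$ and $q_i=\infty$, and the paths $\gamma_i^k$ form the tree $\T_k$. Only its paths depend on $k$. By Lemma \ref{dec}(2), Lemma \ref{decay} and \eqref{osc}, $u_k$ is uniformly $o(1)$-close to a map obtained by gluing the data of $\T_k$. Hence
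$$[\T_k]=[u_k],$$
and the Hausdorff distance between the images of $u_k$ and $\T_k$ tends to zero.

\section{\bf The formula for the least $\alpha$-energy}

\subsection{The energy of a tree}

For $a,b\ge0$ we have
$$(a+b)^n=\inf_{0<\sigma<1}\{a^n\sigma^{1-n}+b^n(1-\sigma)^{1-n}\},$$
the best choice being $\sigma=a/(a+b)$. Apply this at each edge, starting from the leaves. We obtain
\begin{equation}\label{var}
W_\alpha(\T)=\inf\Big\{\sum_i\frac{E(v_i)}{r_i^{\,n-1}}+\sum_{i\ne0}\frac{(\kappa L_i)^n}{(r_{i^-}-r_i)^{n-1}}\Big\},
\end{equation}
where the infimum is over $r_0=1$ and $0<r_i<r_{i^-}$.

The number $r_i$ will record the scale of the $i$-th bubble. Put $r(t)=e^{-n\e t/(n-1)}$. For a path $\gamma:[a,b]\to N$ of length $L$, H\"older's inequality gives
\begin{equation}\label{Hold}
\frac\omega n\int_a^be^{n\e t}|\gamma'|^n\,dt\ge\frac{(\kappa L)^n}{(r(a)-r(b))^{n-1}},
\end{equation}
with equality when the speed is proportional to $r(t)$.

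The following properties are obtained from \eqref{W} by induction.
\begin{enumerate}
\item[(a)] $W_\alpha^{1/n}$ is $1$-Lipschitz in each of the variables $E(v_i)^{1/n}$ and $\kappa L_i$.
\item[(b)] Raising one $E(v_i)$ by $\eta$ raises $W_\alpha$ by at least $\eta$.
\item[(c)] Contracting an edge of length zero, and adding the energies at its ends, does not change $W_\alpha$.
\item[(d)] $W_\alpha(\T)\ge E(\T)+n\kappa G(\T)$.
\end{enumerate}
Deleting a leaf $i\ne0$ with constant $v_i$ preserves the class, and does not increase $W_\alpha$ or $G$. We call a tree \emph{reduced} if it has no such leaf. For a fixed reduced tree,
\begin{equation}\label{expand}
W_\alpha(\T)=E(\T)+n\kappa G(\T)+O(\kappa^2).
\end{equation}

\subsection{The upper bound}

\begin{lem}\label{glue}
Fix a combinatorial tree, Lipschitz maps $v_i$ and a number $\Lambda$. For small $\e>0$, and for all marked points and paths with $W_\alpha(\T)\le\Lambda$,
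$$m_\alpha([\T])\le W_\alpha(\T)+C\e|\log\e|.$$
\end{lem}

\begin{proof}
We may assume that $\T$ is reduced, so that $W^i\ge c>0$ for $i\ne0$. Move the marked points by $O(\e)$, prolonging the paths, so that on each domain they are at least $10\e$ apart. Precompose $v_i$ with a map of bounded Lipschitz constant which collapses the $\e$-balls about the marked points and is the identity outside the $2\e$-balls. By (a), these changes alter $W_\alpha$ by $O(\e)$.

Define $T_0=0$ and
$$T_i=T_{i^-}+1+\frac{n-1}{n\e}\log\Big(1+\frac{\kappa L_i}{(W^i)^{1/n}}\Big).$$
Remove the $\e$-balls and insert the cylinders $[T_{i^-},T_i]\times S^{n-1}$. Map the $i$-th cylinder along $\gamma_i$, with speed proportional to $r(t)$. We have $\e T_i\le C$ and $T_i-T_{i^-}\ge c\kappa L_i/\e$. So this speed is $O(\e/\kappa)$, which is bounded.

Identify the connected sum with $\Sigma$ by nesting the pieces inside the balls removed from $\Sigma$, in normal coordinates. Cylinders become round annuli, and spheres are projected stereographically from $q_i$. This identification is conformal up to a factor $1+O(\e^2)$. Viewed as a map from $\Sigma$, it stretches lengths by at most $\e^{-C}e^{T_i}$ on the $i$-th sphere, and by at most $\e^{-C}e^t$ on the cylinders. Our map has bounded gradient on the spheres and cylinders. By \eqref{Phi}, its $\alpha$-energy on $\Sigma$ is therefore at most
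$$(1+C\e|\log\e|)\Big(\sum_ie^{n\e T_i}E(v_i)+\sum_{i\ne0}\frac\omega n\int_{T_{i^-}}^{T_i}e^{n\e t}|\gamma_i'|^n\,dt\Big).$$
By the equality case of \eqref{Hold}, the second factor is the sum in \eqref{var} with $r_i=r(T_i)$. Each ratio $r_i/r_{i^-}$ is $e^{-n\e/(n-1)}$ times the best one. Hence this sum is at most $(1+C\e)W_\alpha(\T)$.
\end{proof}

Given any tree, deform each $v_i$ to a Lipschitz map of almost least energy in its class, dragging the ends of the paths along. Letting $\alpha\to1$ in Lemma \ref{glue}, we get
\begin{equation}\label{sub}
m([\T])\le\sum_im([v_i])\le E(\T).
\end{equation}

\begin{lem}\label{compact}
Let $u_k$ be minimizers of $E$ with bounded energy. Along a subsequence, the bubble tree $\T$ is independent of $k$, its paths are constant, and $E(u_k)=E(\T)$ for all $k$. In particular, minimizers of $E$ have only finitely many energies below any bound.
\end{lem}

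\begin{proof}
All necks are short, so $\T_k=\T$ and $[u_k]=[\T]$. By lower semicontinuity and \eqref{sub},
$$E(\T)\le\liminf E(u_k)=m([\T])\le E(\T).\qedhere$$
\end{proof}

\begin{prop}\label{upper}
Let $\alpha_k\searrow1$, and let $\mathcal S_k$ be minimizing trees with $W_{\alpha_k}(\mathcal S_k)\le\Lambda$. Then
$$m_{\alpha_k}([\mathcal S_k])\le W_{\alpha_k}(\mathcal S_k)+o(\kappa_k).$$
\end{prop}

\begin{proof}
It suffices to prove this along a subsequence. We may assume that $\mathcal S_k$ is reduced. A constant vertex $i\ne0$ with only one child can be removed by concatenating two paths, and this does not change $W_\alpha$. Every nonconstant minimizing sphere has energy at least $\delta_0$. So the number of vertices is now bounded, and we may fix the combinatorial tree.

Apply Lemma \ref{compact}, on $\Sigma$ or on $S^n$, to the sequence of maps $v_i^k$ at each vertex. Replace $v_i^k$ by its limit tree. This tree has exactly the same total energy, has paths of length zero, and when glued is uniformly $o(1)$-close to $v_i^k$. Each marked point of $v_i^k$ thus becomes a point on one component, and the path ending there has to be prolonged by $o(1)$. If $i\ne0$, root the limit tree at the component which receives $q_i$.

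The new tree has the class $[\mathcal S_k]$. By (a) and (c), $W_\alpha$ has changed by $o(\kappa_k)$. Along a subsequence, the combinatorial type and the maps of the new tree are independent of $k$. The maps are minimizers of $E$, since equality holds in \eqref{sub} for the trees of Lemma \ref{compact}. So they are Lipschitz, and Lemma \ref{glue} applies.
\end{proof}

\subsection{The lower bound}

\begin{prop}\label{lower}
Let $u_k$ be minimizers of $E_{\alpha_k}$ with $\alpha_k\searrow1$ and $E_{\alpha_k}(u_k)\le\Lambda$. Then their bubble trees $\T_k$ are minimizing, and
$$E_{\alpha_k}(u_k)\ge W_{\alpha_k}(\T_k)-o(\kappa_k).$$
\end{prop}

\begin{proof}
Delete the long edges from $\T_k$, and call the remaining components \emph{clusters}. A cluster $A$ is itself a tree with constant paths. It defines a class $H_A$, independent of $k$, of maps on $\Sigma$ if $0\in A$ and on $S^n$ otherwise. If $i$ is the top vertex of $A$, put
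$$r_A=\lambda_i^{n\e/(n-1)}.$$
These numbers are bounded below by Lemma \ref{leaf}. If $i\neq0$, let $A^-$ be the cluster of $i^-$, and let $L_A$ be the length of $u_k(\cdot,\theta_i)|_{[a_i',b_i']}$. Thus $L_A=L_i^k+o(1)$.

\emph{Step 1: the clusters.} Remove from $\Sigma$ the parts $a_i'<t<b_i'$ of the long necks. There remains one region $\Omega_A$ for each cluster. Close up $u_k|_{\Omega_A}$ by cone extensions, using an inversion at the outer boundary when $0\notin A$. This gives a map $f_A^k$ on $\Sigma$ or on $S^n$. By \eqref{osc} it belongs to $H_A$. The metric is Euclidean up to $O(e^{-2h})$ inside the cutting spheres. Hence \eqref{cone} and \eqref{cut} give
\begin{equation}\label{cap}
m(H_A)\le E(f_A^k)\le E(u_k,\Omega_A)+C\e .
\end{equation}

For all $s\ge0$ and $\tau>0$ we have
\begin{equation}\label{tau}
n\Phi(s)\ge s^{n\alpha}\ge\tau^\e(s^n-\tau).
\end{equation}
Suppose that $A$ has top vertex $i\ne0$. Then $\Omega_A$ has volume at most $Ce^{-nb_i'}$. Take $\tau=\e e^{nb_i'}$, so that $\tau^\e=r_A^{1-n}(1+O(\e h))$. By \eqref{cap} and \eqref{tau},
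$$E_\alpha(u_k,\Omega_A)\ge r_A^{1-n}E(f_A^k)-C\e h .$$
This also holds for the cluster of the root, since there $r_A=1$ and $E_\alpha\ge E$.

\emph{Step 2: the long necks.} On the removed part of $Z_i$ use \eqref{tau} with $\tau=\e^2e^{nt}$. By Lemma \ref{leaf} we have $b_i'\le C/\e$, so the integral of $\tau^{1+\e}$ over this part is $O(\e)$. Moreover $r(a_i')-r(b_i')\le r_{A^-}-r_A$. By \eqref{ray} and \eqref{Hold}, the $\alpha$-energy of this part is at least
$$(1-C\e h)\frac{(\kappa L_A)^n}{(r_{A^-}-r_A)^{n-1}}-C\e .$$
Adding all contributions, and using $E_\alpha(u_k)\le\Lambda$, we obtain
\begin{equation}\label{key}
E_\alpha(u_k)\ge\sum_A\frac{E(f_A^k)}{r_A^{\,n-1}}+\sum_{A\not\ni0}\frac{(\kappa L_A)^n}{(r_{A^-}-r_A)^{n-1}}-C\e h .
\end{equation}
In particular, the numbers $\kappa L_i^k$ are bounded.

Let $F_k((e_A)_A)$ denote the quantity \eqref{W} for the tree of clusters, with energies $e_A$ and lengths $L_i^k$. Since $\e h=o(\kappa)$, it follows from \eqref{var}, \eqref{key} and (a) that
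\begin{equation}\label{F1}
E_\alpha(u_k)\ge F_k\big((E(f_A^k))_A\big)-o(\kappa).
\end{equation}

\emph{Step 3: each cluster has least energy.} Fix $\eta>0$. In $\T_k$, glue each cluster into a single map. Deform this map to a Lipschitz map of energy less than $m(H_A)+\eta$, dragging the ends of the long paths along. The deformation is independent of $k$, so the lengths change by a bounded amount. The class is still $[u_k]$. Apply Lemma \ref{glue} and (a), and let $\eta\to0$ after $k\to\infty$. We get
\begin{equation}\label{F2}
E_\alpha(u_k)\le F_k\big((m(H_A))_A\big)+o(1).
\end{equation}
By \eqref{cap}, \eqref{F1}, \eqref{F2} and (b), we have $E(f_A^k)\to m(H_A)$ for every $A$. Lower semicontinuity and \eqref{sub} now give
$$m(H_A)\ge\sum_{i\in A}E(v_i)\ge\sum_{i\in A}m([v_i])\ge m(H_A).$$
So every $v_i$ is a minimizer. Furthermore, \eqref{cap} becomes the inequality
\begin{equation}\label{exact}
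E(f_A^k)\ge\sum_{i\in A}E(v_i),
\end{equation}
which has no error term. Inserting it in \eqref{F1} and using (c), we finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\alpha_k\searrow1$, and let $H_k$ be classes as in the theorem. It suffices to show that $m_{\alpha_k}(H_k)-w_{\alpha_k}(H_k)=o(\kappa_k)$ along a subsequence. If $w_{\alpha_k}(H_k)$ is bounded, Proposition \ref{upper}, applied to almost optimal trees, gives
$$m_{\alpha_k}(H_k)\le w_{\alpha_k}(H_k)+o(\kappa_k).$$
If $m_{\alpha_k}(H_k)$ is bounded, Proposition \ref{lower} gives, along a subsequence,
$$w_{\alpha_k}(H_k)\le m_{\alpha_k}(H_k)+o(\kappa_k).$$
So either bound implies the other, and both inequalities hold.
\end{proof}

The two propositions also show that bubble trees of minimizers satisfy
\begin{equation}\label{id}
E_{\alpha_k}(u_k)=W_{\alpha_k}(\T_k)+o(\kappa_k).
\end{equation}

\section{\bf The necks and the energy identity}

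\subsection{A fixed homotopy class}

\begin{proof}[Proof of Theorem \ref{fixed}]
Testing with Lipschitz maps shows that $m_\alpha(H)\to m(H)$. By \eqref{sub}, a tree in $H$ with $E(\T)=m(H)$ is minimizing. So Lemma \ref{glue} and \eqref{expand} give
\begin{equation}\label{limsup}
\limsup_{\alpha\to1}\frac{m_\alpha(H)-m(H)}{n\kappa}\le\mathcal G(H).
\end{equation}
Let $\T_k$ be the bubble trees of the $u_k$. By \eqref{id} and (d),
$$m_{\alpha_k}(H)\ge E(\T_k)+n\kappa_kG(\T_k)-o(\kappa_k).$$
The number $E(\T_k)$ is independent of $k$ and is at least $m(H)$. It therefore equals $m(H)$. Hence $\mathcal G(H)\le G(\T_k)<\infty$, and by \eqref{limsup} we have $G(\T_k)\to\mathcal G(H)$. This proves the expansion.

By Lemma \ref{leaf}, $M_i>0$ for $i\neq0$. So the lengths $L_i^k$ are bounded, and the paths, parametrized with constant speed, converge uniformly along a subsequence. The limit tree $\T$ lies in $H$, and $L_i\le\liminf L_i^k$. Thus $\T$ attains $\mathcal G(H)$, and $L_i^k\to L_i$. The convergence of the images follows from the end of Section 2.

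For a short neck, both sides of \eqref{rate} vanish in the limit. For a long neck $Z_i$, let $A$ be the cluster of $i$, and define $\ell_i$ by $r_A/r_{A^-}=r(\ell_i)$. Then $\ell_i=\log(\lambda_{i^-}/\lambda_i)+O(h)$, and
$$r_A^{1-n}-r_{A^-}^{1-n}\ge n\e\ell_i,\qquad r_{A^-}-r_A\le\frac{n\e\ell_i}{n-1}.$$
Put $\xi_i=\e^{1/n}\ell_i$. From \eqref{key} and \eqref{exact} we get
$$\frac{m_\alpha(H)-m(H)}{\e^{1-1/n}}\ge\sum_{Z_i\text{ long}}\Big(nM_i\xi_i+\frac\omega n\,L_A^n\,\xi_i^{1-n}\Big)-o(1).$$
The infimum of the $i$-th term over $\xi_i>0$ is $n\kappa\e^{1/n-1}M_i^{1-1/n}L_A$. The sum of these infima has the same limit as the left side. So $\xi_i$ converges to the minimum point of the limiting function, which is the right side of \eqref{rate}.
\end{proof}

In an optimal tree, each neck is a shortest geodesic in its homotopy class. Suppose that three necks of positive length meet at a constant vertex $i\ne0$ with children $j$ and $j'$. Moving this vertex shows that the three unit tangents, with the weights $M_i^{1-1/n}$, $M_j^{1-1/n}$, $M_{j'}^{1-1/n}$, add up to zero. Here $M_i=M_j+M_{j'}$. For surfaces it follows that the two outgoing necks are orthogonal, whatever their energies are.

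\subsection{Varying classes}

\begin{proof}[Proof of Theorem \ref{vary}]
Part (1) follows from \eqref{id}, because the numbers $\kappa_kL_i^k$ are bounded and \eqref{W} is strictly increasing in each length.

If the finiteness condition in (2) holds, then along a subsequence the class is fixed, and Theorem \ref{fixed} gives the energy identity.

Suppose instead that infinitely many classes satisfy $m(H)\le\Lambda$, and let $\Lambda'>\Lambda$. We argue as in \cite[Lemma 3.6]{LW2}. The function $\alpha\mapsto m_\alpha(H)$ is nondecreasing and is an infimum of continuous functions. So it is right continuous. It is also left continuous at every $\alpha_0>1$. Indeed, minimizers for $\alpha\nearrow\alpha_0$ subconverge uniformly to a map $u\in H$. This map satisfies $E_{\alpha'}(u)\le\lim m_\alpha(H)$ for all $\alpha'<\alpha_0$, and hence also for $\alpha'=\alpha_0$.

For fixed $\alpha>1$, the compact embedding $W^{1,n\alpha}\subset C^0$ shows that only finitely many classes satisfy $m_\alpha(H)\le\Lambda'$. So there are classes $H_k$ with
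$$m(H_k)<\Lambda'<m_{1+1/k}(H_k).$$
By continuity, $m_{\alpha_k}(H_k)=\Lambda'$ for some $\alpha_k\in(1,1+1/k)$. If the energy identity held for the corresponding minimizers, then $\Lambda'$ would be a finite sum of energies of minimizers of $E$. By Lemma \ref{compact}, such sums form a discrete set. We choose $\Lambda'$ outside it.
\end{proof}

\subsection{The example of Li and Wang}

Let $\Sigma=S^2$, and let $N$ be the manifold of \cite{LW2}. It consists of two flat tori $\R^3/2\pi\mathbb Z^3$ joined through a small totally geodesic sphere $S$, whose area we denote by $a$. It is shown in \cite[Section 3.1]{LW2} that every nonconstant harmonic sphere of energy at most $3a$ maps into $S$. Its energy is then $a$ times the absolute value of its degree. The lifts of $S$ to the universal cover form a basis of $\pi_2(N)$.

The classes used in \cite{LW2} are represented by $\pm[S']\pm[S'']$, where $S'$ and $S''$ are distinct lifts. Let $L$ be the distance between these lifts. A minimizing tree in such a class $H$ with $E(\T)<3a$ has exactly two nonconstant vertices, one on each lift. Let $L'$ and $L''$ be the lengths of the paths which lead to them from their last common ancestor. Then $L'+L''\ge L$, and
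$$W_\alpha(\T)\ge(\sqrt a+\kappa L')^2+(\sqrt a+\kappa L'')^2\ge2(\sqrt a+\kappa L/2)^2 .$$
Equality holds for a constant root at the midpoint of a shortest segment between the lifts. Theorem \ref{main} therefore gives
$$m_\alpha(H)=\Big(\sqrt{2a}+L\sqrt{\pi(\alpha-1)}\Big)^2+o(\sqrt{\alpha-1}),$$
uniformly as long as the square stays below a constant less than $3a$. This identifies the energy lost in their counterexample.

Branching occurs on the same manifold. Take the sum of the three lifts located at $2\pi e_1$, $2\pi e_2$, $2\pi e_3$ in one punctured copy of $\R^3$, and put $d=2\sqrt2\,\pi$. A tree of least energy in this class has exactly these three nonconstant vertices. As $S$ shrinks, a tripod with constant root has cost $\sqrt a\,(\sqrt3\,d+o(1))$. A network with no junction away from the three spheres costs at least $\sqrt a\,(2d-o(1))$. So, if $S$ is small enough, the necks of minimizing $\alpha$-harmonic maps in this class meet at a point which lies on none of the bubbles.

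\end{document}
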